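\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\pf{\noindent\emph{Proof: }}
\def\stop{\hfill$\square$}
\newcommand{\dbar}{\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}

\title{Holomorphic Polygons in Closed Symplectic Manifolds: Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The structure constants of a Fukaya category are power series which count holomorphic polygons. Gromov compactness makes each coefficient finite, but does not control their growth. For any closed symplectic manifold and any finite collection of closed spin Lagrangians in general position, we perturb the polygons so that the $A_\infty$ relations hold and the counts grow at most exponentially. Disc and sphere bubbling are unrestricted. The resulting Fukaya category converges near the large volume limit, and is independent of choices up to convergent homotopy equivalence.
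\end{abstract}

\tableofcontents

\section{Introduction}

An exact statement takes some time to set up. It appears as Theorem \ref{main}, and this introduction only describes it.

The Fukaya category is built by counting holomorphic polygons with Lagrangian boundary conditions, a polygon of area $A$ having weight $T^A$. Compactness theorems in the style of Gromov \cite{gromov} make the count at each area finite, so the result is a formal series in $T$. An infinitesimal parameter of the same kind underlies Parker's exploded torus fibrations \cite{parker}, where compactness is proved in the adiabatic limits that make curves tropical. Such limits are studied in order to learn about the geometry near them. In mirror symmetry, for example, $T$ is meant to be a small number, a coordinate on a family of complex manifolds. One therefore needs the series to converge. This has been expected since \cite{kontsevich}, but the general constructions \cite{FOOO,AJ} work over the Novikov ring.

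In exact and monotone situations the sums are finite. The other published cases known to us rest on computing the series, as for elliptic curves \cite{PZ} and semi-Fano toric manifolds \cite{CLLT}. Fukaya \cite{fukaya} proved a general convergence theorem in the $T$-adic topology, which does not restrict the size of the coefficients. For closed curves, exponential growth is conjectured in \cite{zinger}; see \cite{mclean} for a factorial bound on projective varieties and \cite{iritani} for convergence in the presence of a torus action. Quantitative forms of compactness appear in \cite{GS,groman,swaminathan}. These control the shape of a curve of given area, rather than the number of such curves.

We prove an exponential bound for a general closed symplectic manifold and a general closed spin Lagrangian with transverse double points. This includes any finite transverse collection of embedded spin Lagrangians. There is no assumption on Chern or Maslov classes, and the symplectic form need not be rational.

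The starting point is the decomposition in \cite{parker} of a holomorphic curve into thick pieces and necks. For curves of area $A$ we need a version with $O(A)$ pieces, each having geometry bounded independently of $A$. We attach an independent random perturbation to each piece. The perturbed moduli space is then covered by exponentially many Lipschitz graphs of dimension $O(A)$, with a uniform Lipschitz constant for supremum norms. As in the Kac--Rice formula, the expected number of solutions is an integral of Jacobians, and so is at most $C^A$.

The main difficulty is to say which piece receives which perturbation, in a way that survives bubbling. We do this using coordinate charts on the domain, called markers, which are determined by the local behaviour of the map. When a polygon breaks, its markers are shared between the two parts. Their perturbations are independent, so the $A_\infty$ relations hold on average. Averaging over families of perturbations in a de Rham model is an idea from \cite{fukaya}. Markers are slices in the sense of Palais \cite{palais}, and the counting in Lemma \ref{counting} is a form of the well separated pair decomposition of \cite{CK}.

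Three limitations should be stated. First, the theorem concerns the operations constructed here. We show that they are independent of choices and reproduce the unperturbed counts where those are transverse, but we do not compare them with the Kuranishi formalism of \cite{FOOO}, and we do not construct units. Second, as with the Hamiltonian perturbations in \cite{BCS}, the operations are only weakly filtered: each input may cost an arbitrarily small amount $\epsilon$ of area. Third, convergence is proved only for small $T$.

\section{Definitions}

\subsection{Polygons}

Let $(X,\omega)$ be a closed symplectic manifold and $J$ a compatible almost complex structure. Let $L\to X$ be a Lagrangian immersion of a closed, oriented, spin manifold, injective apart from transverse double points. Set $\cR:=L\times_XL$. This is the union of $L$ and two points for each double point. Fix an embedding $X\subset\R^q$ and a complex linear surjection $\pi:X\times\C^q\to TX$.

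Let $U$ be the closed upper half plane, $G$ the group of complex affine maps of $\C$, and $G_\R$ the subgroup preserving $U$.

\begin{defn}
A polygon with $k$ inputs consists of real points $x_1<\dots<x_k$, a continuous finite energy map $u:U\cup\{\infty\}\to X$, and a lift to $L$ of each of the $k+1$ closed boundary arcs between $x_0:=\infty,x_1,\dots,x_k$. Polygons related by $G_\R$ are identified.
\end{defn}

The two lifts at $x_i$ define $\ev_i\in\cR$, their order being reversed at the output $x_0$. If they differ, $x_i$ is a corner. A polygon has a homology class $\beta$ relative to the image of $L$.

A \emph{component} is either a polygon with some extra interior points, or a map of $\C\cup\{\infty\}$ with some points in $\C$. All the chosen points other than $\infty$ are called \emph{special}. We extend a disc component to $\C$ by $u(\bar z)=u(z)$ and reflect its special points, so every component may be regarded as a map on $\C$.

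We use the following standard facts about the equation $\dbar_Ju=\nu$, where $\nu$ is a smooth inhomogeneous term which decays exponentially on strip-like ends; see \cite{FOOO,AJ}.
\begin{enumerate}
\item Regular solutions form a smooth manifold of dimension $\ind D+k-2$, where $D$ is the linearized operator. The spin structure and a choice at each double point orient it.
\item Near a regular pair of solutions joined at a boundary node, solutions are parametrized homeomorphically by $\mathcal V\times(\ell_0,\infty]$. Here $\mathcal V$ is a neighborhood in the manifold of such pairs, and the last coordinate is the length of the neck. The resulting boundary orientations give the signs in the $A_\infty$ relations.
\end{enumerate}

We shall choose, in this order, a small number $\kappa$, the markers and the space $W$ below, a small number $\eta$, and a small number $\epsilon$. Constants $C_0$, $c_0$, and those implicit in $\approx$, are \emph{absolute}: they depend only on the data already fixed. Constants $C$, $c$ may also depend on $\kappa$, the markers and $W$. In an exponential bound $C^N$ they may depend on $\eta$ and $\epsilon$ too. No constant depends on the polygon, on $k$, or on $\beta$.

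\subsection{Markers}

Let $\mathcal D$ be the space of discs $B_p=B(z_p,r_p)\subset\C$, written $p=(z_p,r_p)$. Give it the metric of hyperbolic $3$-space, so that
\[e^{\dist(p,p')}\approx\frac{(r_p+r_{p'}+|z_p-z_{p'}|)^2}{r_pr_{p'}}.\]
We call an element $g\in G$ a \emph{frame}, and associate to it the disc $g(B(0,1))$.

Let $Y$ be $\C$ or $\mathcal D$, and let $\cP$ be a closed ball in $L^\infty(Y,\R^q)$. This is compact in the weak$*$ topology, and $G$ acts on it by composition. A \emph{test integral} of $P\in\cP$ is its integral against a smooth compactly supported function. Given a compact set $Y_0\subset Y$, let $|P-P'|_g$ be the supremum of the test integrals of $(P-P')\circ g$ against functions supported in $Y_0$ with $C^1$ norm at most $1$.

\begin{lemma}\label{markers}
Let $\cP_0\subset\cP$ be a compact set of functions with discrete stabilizers in $G$, and let $\mathcal O$ be an open neighborhood of $\cP_0$. There is a $G$-equivariant rule assigning to each $P\in\cP$ a collection of frames $g_a$, with weights $\chi_a\in[0,1]$, so that:
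\begin{enumerate}
\item Each $P\circ g_a$ lies in $\mathcal O$, and a unit ball in $G$ contains a bounded number of the $g_a$.
\item If $P\circ g\in\cP_0$, then some $g_a$ of weight $1$ is within distance $1$ of $g$.
\item For a suitable $Y_0$, a frame $g_a$ of positive weight continues uniquely to a frame of any $P'$ with $|P-P'|_{g_a}\le c$. The frame and its weight change by at most $C|P-P'|_{g_a}$, and they vary smoothly when test integrals do.
\end{enumerate}
\end{lemma}

\pf Fix $P_0\in\cP_0$. No nonzero element of the Lie algebra of $G$ annihilates the distribution $P_0$. So there are four test integrals $f:\cP\to\R^4$ for which $g\mapsto f(P_0\circ g)$ has invertible derivative at the identity. The function $g\mapsto f(P\circ g)$ depends continuously on $P$ in $C^2_{loc}$. For $P$ in a neighborhood $V\subset\mathcal O$ of $P_0$, it is therefore invertible on a fixed ball, with uniform bounds.

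Let $\chi$ be a smooth function of finitely many test integrals, supported in $V$ and equal to $1$ near $P_0$. Select the frames $g$ with $P\circ g\in V$ and $f(P\circ g)=f(P_0)$, and give them weight $\chi(P\circ g)$. They are uniformly separated. By the implicit function theorem they satisfy item 3, and item 2 when $P\circ g$ is near $P_0$. Take the disjoint union of finitely many such rules. \stop

\medskip
We apply this lemma twice. Write $D_0:=B(0,10^{-2})$ and $D_1:=B(1,10^{-2})$.

For markers of the \emph{first kind}, take $Y=\C$ and $P=u$. Let $\cP_0$ consist of the functions which satisfy
\[c_0\kappa|z-w|\le|P(z)-P(w)|\le C_0\kappa|z-w|\quad\text{on }B(0,3).\]
The constants are chosen so that this holds, with room to spare, for complex linear maps of norm $\kappa$ into a tangent space of $X$. Such functions are injective on $B(0,3)$, so their stabilizers are discrete. Let $\mathcal O$ require that each of $D_0$, $D_1$ contains two fixed small discs on which the averages of $P$ differ by more than an absolute multiple of $\kappa$.

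Choose a smooth map $\Phi:X\to\R^q$ which is constant near each double point, has $|d\Phi|\le C_0$, and differs from the embedding by a much smaller multiple of $\kappa$. Define a measure on $\C$ by
\[m_u:=\hbar^{-1}|d(\Phi\circ u)|^2\,dA+\sum_{x\text{ special}}\delta_x,\qquad \hbar:=c_0\kappa^2.\]
By the Poincar\'e inequality, $c_0$ can be chosen so that the first term gives mass at least $2$ to $g_aD_0$ and to $g_aD_1$ for every marker of the first kind.

For markers of the \emph{second kind}, take $Y=\mathcal D$ and
\[P=\theta_u,\qquad\theta_u(p):=\varsigma(m_u(B_p)),\]
where $\varsigma$ is smooth and monotone, vanishes on $[0,\frac12]$, and equals $1$ on $[1,\infty)$. Say that $P$ has a \emph{spike} at $(z,s)$ if $P=1$ on almost all discs containing $B(z,s)$, and $P=0$ on almost all discs inside $B(z,100s)\setminus B(z,s)$. Let $\cP_0$ consist of the functions with spikes at $(0,s)$ and $(1,s')$ for some $s,s'\in[s_0,10^{-4}]$. The absolute constant $s_0$ is fixed in Lemma \ref{depth}.

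These functions have discrete stabilizers. Indeed, suppose the vector field $(Az+B)\partial_z$ preserves one. If $|B|>100|A|s$, its flow carries $B(0,2s)$ into the surrounding annulus, which is impossible. So $|B|\le|A|/100$. Likewise $|A+B|\le|A|/100$, and hence $A=B=0$. Let $\mathcal O$ require that the averages of $P$ over the discs inside $D_0$, and over those inside $D_1$, with fixed suitable weights, are positive.

We add to both rules their complex conjugates, so the markers of a disc component are symmetric about $\R$. Write $(z_a,r_a)$ for the disc of a marker $a$. Every marker satisfies
\begin{equation}\label{mass}
m_u(g_aD_0)\ge\tfrac12,\qquad m_u(g_aD_1)\ge\tfrac12.
\end{equation}

Markers vary smoothly in smooth families of polygons. To see this for the second kind, note that $\Phi\circ u$ is smooth on $U$, even at corners. A disc containing no special point either misses $\R$, or meets it in an interval contained in some $[x_i,x_{i+1}]$. So the $x_i$ enter the test integrals of $1-\theta_u$ as limits of integration of smooth functions.

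\subsection{The perturbed equation}

Let $W$ be a finite dimensional space of smooth $\C^q$-valued $(0,1)$-forms supported in a disc $B(0,R_W)$. It is fixed in Lemma \ref{inverse}. Let $\mathbb B\subset W$ be the unit ball for the $C^3$ norm, with its uniform probability measure. Suppose each marker $a$ is given a parameter $\xi_a=(\xi_{a,j})_{j\ge0}\in\mathbb B^{\mathbb N}$. Our equation is
\begin{equation}\label{equation}
\dbar_Ju=\pi_u\Xi,\qquad\Xi:=\epsilon\sum_a\chi_a\sum_{j\ge0}2^{-10j}\,(g_a2^j)_*\xi_{a,j}.
\end{equation}
Here $g_a2^j$ is the frame $z\mapsto g_a(2^jz)$. For a disc component the equation is imposed on $U$.

\begin{defn}
A solution is a component satisfying (\ref{equation}) which is either nonconstant or has a stable domain. A stable solution is a tree of solutions, rooted at a disc, in which the point $\infty$ of each other component is joined to a special point of its parent, with matching values.
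\end{defn}

The equation on a component does not depend on what is attached at its special points. This is the reason for the function $\varsigma$.

Fix $k$ and $\beta$. Let $M$ exceed the number of markers of any solution with these data; Corollary \ref{energy} will show that such an $M$ exists. Choose $\xi^1,\dots,\xi^M\in\mathbb B^{\mathbb N}$ independently. Near a given polygon, each injection of its markers into $\{1,\dots,M\}$ gives an equation, which we call a \emph{branch}. Give the branches equal weights adding to $1$. Markers of weight zero do not affect the weighted union of the solution sets, so these unions fit together to a space $\mathcal M_\xi$.

\begin{defn}\label{kernel}
The current $K_{k,\beta}$ on $\cR^{k+1}$ is defined by the expected value
\[\langle K_{k,\beta},\alpha\rangle:=\mathbb E\int_{\mathcal M_\xi}\ev^*\alpha.\]
\end{defn}

Lemma \ref{bound} shows that this makes sense. After averaging, each marker simply carries an independent random parameter, so $K_{k,\beta}$ does not depend on $M$.

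\subsection{Forks and necks}

The \emph{seeds} of a component are its special points, regarded as discs of radius $0$, and its markers of the first kind and weight $1$. For seeds $a,b$, possibly equal, write $\langle a,b\rangle:=|z_a-z_b|+r_a+r_b$. A \emph{fork} is a disc $(z_a,\langle a,b\rangle)$ of positive radius. Every fork has $m_u$ mass at least $1$. Define
\[r(z):=\min\Big\{\min_{x\text{ special}}|z-x|,\ \min_{p\text{ fork}}(r_p+|z-z_p|)\Big\},\qquad
\tau(z):=\max_{p\text{ fork}}e^{-\dist((z,r(z)),p)}.\]
If there are no forks set $\tau:=0$, and if there are no seeds set $r:=|z|$. The function $r$ is $1$-Lipschitz. We call $B(z,r(z)/10)$ a \emph{Whitney disc}.

For a nonempty set $I$ of seeds, let $s_I$ be the largest value of $\langle a,b\rangle$ with $a,b\in I$. Let $S_I\le\infty$ be the smallest value with $a\in I$ and $b\notin I$. If $S_I\ge10^6s_I$, call
\[\{10s_I<|z-c_I|<S_I/10\}\]
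a \emph{neck}. Here $c_I$ is the centre of a seed in $I$, or its real part if $I$ is symmetric about $\R$ on a disc component. Each special point, and $\infty$, is surrounded by an infinite neck.

By the triangle inequality, the sets $I$ which occur are nested or disjoint, and so the necks are disjoint. On a neck,
\[r\approx|z-c_I|,\qquad\tau\approx\frac{s_I}{|z-c_I|}+\frac{|z-c_I|}{S_I}.\]
Outside the necks $\tau\ge c_0$. For if $\tau(z)$ is small, the seeds at distance comparable to $r(z)$ form a tiny isolated cluster, whose neck contains $z$. On a disc component, a neck is either centred on $\R$ or disjoint from it.

\section{Estimates}

In this section we bound the geometry of a solution in terms of $r$ and $\tau$, and then cover the set of all solutions by Lipschitz graphs. The section ends with Propositions \ref{boxes} and \ref{graph}, which are what the exponential bound needs. We use the following notation.
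\begin{enumerate}
\item $N$ is an upper bound for $1+m_u(\C)$.
\item $\alpha_0\le1$ is the least absolute value of an exponent $\alpha$ for which $z^\alpha$ times a vector has boundary values on the two tangent planes at a double point. If there are no double points, $\alpha_0:=1$. Fix $0<\delta\le\frac1{100}$ with $2\delta<\alpha_0$.
\end{enumerate}

\begin{lemma}\label{counting}
Let $m$ be a finite measure on $\C$. Call $p\in\mathcal D$ branching if there are discs $D',D''$ within distance $R$ of $p$, each of mass at least $1$, with $10D'\cap10D''=\emptyset$. A $1$-separated set of branching discs has at most $C_R\,m(\C)$ elements.
\end{lemma}

\pf Take a finite such set. Go through all the discs $D',D''$ in order of increasing radius, keeping each one which misses those already kept. At most $m(\C)$ are kept, and each $2D'$ or $2D''$ contains the centre of a kept disc. So each $p$ is at bounded distance from $(z',|z'-z''|)$ for two kept centres $z',z''$.

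Order the centres as $z_1,z_2,\dots$, choosing each $z_i$ to maximize its distance $\rho_i$ from its predecessors. Put $t:=|z'-z''|/4$. The centres with $\rho_i\ge t$, including $z_1$, are $t$-dense among all centres. So two distinct ones lie within $t$ of $z'$ and $z''$ respectively. The later of these has $t\le\rho_i\le6t$. Thus $p$ is at bounded distance from one of the discs $(z_i,\rho_i)$. \stop

\medskip
By (\ref{mass}), markers are branching for $2m_u$. So are forks, since a fork either is near a marker or contains two small separated seeds. Hence a component has at most $CN$ markers, and a maximal $1$-separated set $\mathcal N$ of forks has at most $C_0N$ elements. It follows that $\int\tau\,r^{-2}dA\le C_0N$.

\begin{lemma}\label{sum}
Given a disc $(z,\rho)$, put $D_a:=1+|z-z_a|/r_a$ and $d_a:=\dist((z,\rho),a)$. Suppose that $\rho\le Cr_aD_a$ for every marker $a$. Then
\[\sum_ae^{-d_a/3}D_a^{-5}\le C.\]
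In the coordinate of $(z,\rho)$, the contribution of $a$ to $\Xi$ and its first three derivatives are at most $C\epsilon e^{-d_a}D_a^{-9}$ at the centre.
\end{lemma}

\pf Here $e^{d_a}$ is comparable to $r_aD_a^2/\rho$. Fixing $d_a$ up to $1$ and fixing $D_a\approx2^i$ therefore determines $r_a$ up to a bounded factor, and leaves at most $C4^i$ markers. This gives the sum. In the frame $g_a$, the $i$th derivative of the contribution of $a$ is at most $C\epsilon D_a^{-11-i}$. Rescaling gives the second claim. \stop

\begin{prop}\label{gradient}
Every solution has a fork. All its markers are within an absolute distance of forks, and
\[r|du|+r^2|\nabla du|\le C_0\kappa\,\tau^{2\delta},\qquad r|\Xi|\le C\epsilon\,\tau^{1/2}.\]
\end{prop}

\pf We first show that $\Lambda:=\max r|du|$ is at most $C_0\kappa$. Finiteness of the energy gives $r|du|\to0$ at special points and at $\infty$, so the maximum is attained at some $z$. Suppose $\Lambda\ge\kappa$, and put $\rho:=\kappa/|du(z)|=\kappa r(z)/\Lambda$.

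By (\ref{mass}), each disc $g_aD_0$ contains a special point or a point where $|du|\ge c_0\kappa/r_a$. Therefore
\begin{equation}\label{markerscale}
r(z_a)\le C_0r_a\Lambda/\kappa.
\end{equation}
So Lemma \ref{sum} applies at scale $\rho$ throughout $B(z,r(z)/2)$. In the coordinate of $(z,\rho)$ this disc has radius $\Lambda/2\kappa$. On it $|du|\le2\kappa$, and $\Xi$ is $O(\epsilon)$ in $C^3$.

If $\kappa$ and then $\epsilon$ are small, elliptic regularity makes $(u-u(z))/\kappa$ close in $C^1$, on subdiscs of any prescribed absolute radius, to a holomorphic map into $T_{u(z)}X$. This map has a linear Lagrangian boundary condition if $\R$ is met. Its derivative is bounded by $2$ and has norm about $1$ at the origin. If $\Lambda/\kappa$ exceeds an absolute constant, Schwarz reflection and Cauchy's estimate make this derivative nearly constant on $B(0,10)$. In the frame with centre $z+5i\rho$ and radius $\rho$, the map $u$ then lies in the set $\cP_0$ of the first kind. So there is a seed nearby, and $r(z)\le C_0\rho$. This says that $\Lambda\le C_0\kappa$.

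Now (\ref{markerscale}) lets us use Lemma \ref{sum} with $\rho=r(z)$. So $\Xi$ is $O(\epsilon)$ in $C^3$ at the scale of each Whitney disc.

Next we treat a neck, in the manner of the cylinder estimates of \cite{parker}. Use the coordinate $\log(z-c_I)$, with real part $t$. Let $h(t)$ be the maximum of $|du|$ on the circle or half circle at $t$, and let $n(t)$ be the $C^1$ size of $\Xi$ there. There is an absolute $T_0$ so that
\begin{equation}\label{three}
h(t)\le e^{-2\delta T_0}\max h+C_0\max n,
\end{equation}
where the maxima are over $[t-T_0,t+T_0]$, whenever this interval lies in the neck. Otherwise let $\kappa\to0$ and $C_0\to\infty$, and rescale the target by $\max h$. The limit is a holomorphic map of a cylinder, or of a strip with linear boundary conditions. Its derivative is a sum of modes with exponents of absolute value at least $\alpha_0$. At the centre it is therefore $O(e^{-\alpha_0T_0})$, a contradiction for large $T_0$. Iterating (\ref{three}) gives
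\begin{equation}\label{weak}
r|du|\le C_0\kappa\,\tau^{2\delta}+C\epsilon .
\end{equation}

Consider any marker $a$. If $r\le r_a/100$ somewhere in each of $g_aD_0$ and $g_aD_1$, there is a small seed near each of these discs, and these two seeds make a fork near $a$. Otherwise $r>r_a/100$ on one of the discs. That disc contains no special point, so by (\ref{mass}) it contains a point $z$ with $|du|\ge c_0\kappa/r_a$. Then $r(z)\approx r_a$, and (\ref{weak}) gives $\tau(z)\ge c_0$. Again $a$ is near a fork.

It follows that $e^{-d_a}\le C_0\tau$ in Lemma \ref{sum}, so $\Xi$ and its derivatives are $O(\epsilon\tau^{1/2})$ at the Whitney scale. Iterating (\ref{three}) again removes the last term of (\ref{weak}). Elliptic regularity gives the bound on $\nabla du$. If there were no forks, then $u$ would be constant and its domain unstable. \stop

\begin{cor}\label{energy}
A stable solution with $k$ inputs, class $\beta$ and energy $E$ satisfies
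\[E\le2\omega(\beta)+C\epsilon^2k,\qquad\omega(\beta)+\epsilon(k-1)\ge\epsilon(k+1)/4.\]
\end{cor}

\pf On a component with energy $E'$ and $n$ special points,
\[\int|\Xi|^2\le C\epsilon^2\int\tau r^{-2}\le C\epsilon^2(E'+n).\]
Since each component has a fork, it either has a stable domain or contains a marker of the first kind, and in the latter case $E'\ge c$. So the tree has at most $C(E+k)$ components and special points. The energy identity gives $\omega(\beta)\ge E-C\epsilon^2(E+k)$, which proves the first inequality. The second follows for $k\ge2$ if $\epsilon$ is small. For $k\le1$, some component has an unstable domain, so $E\ge c$ and the second inequality again follows. \stop

\begin{lemma}\label{compact}
Consider a sequence of polygons which are solutions, with $k$ and $\beta$ fixed, and with parameters from a fixed finite list. A subsequence converges to a stable solution. Markers of positive weight in the limit are limits of markers with the same parameters. If instead $\epsilon\to0$, the limit is a stable $J$-holomorphic polygon.
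\end{lemma}

\pf The number of seeds is bounded. Pass to a subsequence in which the ratios of all the numbers $\langle a,b\rangle$ converge in $[0,\infty]$. The forks then fall into groups of bounded diameter, separated by necks of diverging length. In a frame at each group, Proposition \ref{gradient} gives convergence away from finitely many points. It also shows that the middles of the long necks have vanishing diameter and energy. So we get a tree of components with matching values, each having a stable domain or positive energy. We discard the mirror images of sphere components.

Every pinched neck encloses a seed. Hence on each component $m_u$ converges to the measure of the limit, except that the atom at a node has some mass $\ge1$ instead of mass $1$. The function $\varsigma$ does not detect this difference. So the test integrals of $u$ and $\theta_u$ converge, and with them the markers. Markers stay near forks, so each belongs to a group. By Lemma \ref{sum} its effect on other groups tends to $0$. Each component therefore satisfies (\ref{equation}). The argument for $\epsilon\to0$ is the same. \stop

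\medskip
A fork need not have a marker close to it. The next lemma says that it does on average.

\begin{lemma}\label{depth}
There are absolute constants $s_0$ and $R_1$ with the following property. For any solution and each $p\in\mathcal N$, there are a marker $a(p)$ of weight $1$ and an integer $j(p)\ge0$ so that:
\begin{enumerate}
\item The frame $\gamma_p:=g_{a(p)}2^{j(p)}$ is within an absolute distance of $p$.
\item The marker $a(p)$ is joined to $p$ by a chain of forks with steps at most $R_1$.
\item $\sum_pj(p)\le C_0N$.
\end{enumerate}
\end{lemma}

\pf Let $a$ be a seed and $s\ge r_a$. If no fork is within a certain absolute distance $R_0$ of $(z_a,s)$, then $\theta_u$ has a spike there. Indeed, $B(z_a,s)$ has mass at least $1$. The surrounding annulus lies deep in a neck, so it has mass less than $\frac12$ by Proposition \ref{gradient}. Put $\vartheta:=10^{-6}e^{-R_0}$ and $s_0:=\vartheta^3$.

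We claim that for a suitable $R_1$, every fork $p$ has within distance $R_1$ either a marker of weight $1$, or two \emph{children}. By this we mean forks $p',p''$ for which $100B_{p'}$ and $100B_{p''}$ are disjoint and contained in $2B_p$.

Let $p$ come from seeds $a,b$. If $r_a$ or $r_b$ exceeds $\vartheta r_p$, that seed is the required marker. Otherwise, at each of $(z_a,\vartheta r_p)$ and $(z_b,\vartheta r_p)$ there is a spike or a nearby fork. Two forks are children. Two spikes give a marker of the second kind with weight $1$. If there is one spike and one fork $p'$, apply the same reasoning to $p'$. We find a marker, or two children, or a spike under $p'$ of scale at least $s_0r_p$. Together with the first spike, this last gives a marker. The claim follows.

Let $t(p)$ be the least number of passages from a fork to a child needed to come within $R_1$ of a marker of weight $1$. By induction, $m_u(2B_p)\ge2^{t(p)}$. So if $t(p)\ge t\ge1$, then $p$ is branching for $2^{1-t}m_u$. By Lemma \ref{counting}, at most $C_0N2^{-t}$ elements of $\mathcal N$ have $t(p)\ge t$.

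The marker $a(p)$ reached in this way has its disc inside $C_0B_p$, and its radius is at least $e^{-R_1(t(p)+1)}r_p$. Let $j(p)$ be the least $j\ge0$ with $2^jr_{a(p)}\ge r_p$. Then $j(p)\le C_0(t(p)+1)$, and the sum converges as required. \stop

\medskip
Fix a solution $u_0$, with its functions $r$ and $\tau$. For a one-form $f$, and a section $v$ of $u_0^*TX$ tangent to $L$ along the boundary, define
\[\|f\|:=\sup_z\ \tau(z)^{-\delta}\Big(r(z)^2\int_{B(z,r(z)/10)}|f|^4\Big)^{1/4},\qquad\|v\|:=\sup|v|+\|\nabla v\|.\]
Such a $v$ has a limit at each special point and at $\infty$, which is $0$ at a corner. Let $\ev(v)$ be the list of these limits. Let $\mathcal I$ be the set of pairs $(a(p),j(p))$. For $\zeta\in W^{\mathcal I}$, let $\|\zeta\|$ be the largest $C^0$ norm of an entry. Define
\[\mathcal L(v,\zeta):=\Big(Dv-\pi_{u_0}\sum_{(a,j)\in\mathcal I}(g_a2^j)_*\zeta_{a,j},\ \ev(v)\Big),\]
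where $D$ is the linearization of $\dbar_J$ at $u_0$.

\begin{lemma}\label{inverse}
The space $W$ can be chosen so that, for small $\kappa$, the operator $\mathcal L$ has a right inverse $Q$ of absolutely bounded norm.
\end{lemma}

\pf Cover the domain, with absolutely bounded overlap, by the necks and by Whitney discs on which $\tau\ge c_0$. Choose a subordinate partition of unity $\varphi_i$. Choose cutoffs $\varphi_i'$ equal to $1$ on the support of $\varphi_i$, with derivatives of size $O(1/r)$ supported where $\tau\ge c_0$.

By Proposition \ref{gradient}, each piece has image of diameter at most $C_0\kappa$. So it maps to a chart in which the relevant sheets of $L$ are linear. There $D$ differs from a constant coefficient $\dbar$ operator by an operator of norm at most $C_0\kappa$. The constant coefficient operator has an absolutely bounded right inverse $T_i$. On a neck this is found mode by mode. The inequality $\delta<\alpha_0$ deals with the nonconstant modes, and the constant mode stays bounded because $\tau^\delta$ is integrable along the neck. On an infinite neck which is not at a corner, we may add a constant to prescribe the limit.

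Given $f$ and prescribed limits, all of norm at most $1$, put $v:=\sum\varphi_i'T_i(\varphi_if)$, with these constants added. Then $\|v\|\le C_0$, and
\[Dv=f+f'+O(\kappa),\]
where $f'$ is the sum of the terms involving $\dbar\varphi_i'$. These terms are bounded in $C^{1/2}$ at the Whitney scale, and are supported where $\tau\ge c_0$. Each lies at an absolute distance from some $p\in\mathcal N$. Lifting through $\pi$ and extending across $\R$, we can write $f'=\pi_{u_0}\sum_p(\gamma_p)_*f_p$. The $f_p$ depend linearly on the data, are absolutely bounded in $C^{1/2}$, and are supported in $B(0,R_W-1)$ for an absolute $R_W$.

Choose a finite rank smoothing operator which approximates all such $f_p$ closely in $C^0$, and let $W$ be its image. By the summation in Lemma \ref{sum},
\[\Big\|\sum_p(\gamma_p)_*f_p\Big\|\le C_0\max_p\|f_p\|_{C^0}\]
for any forms $f_p$ supported in $B(0,R_W)$. So taking $\zeta$ to consist of the approximations to the $f_p$ gives a bounded right inverse up to an error of norm less than $\frac12$. A Neumann series completes the proof. \stop

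\medskip
We now compare different solutions. Fix an absolute $\ell_0$ much larger than $R_1$. Call a finite neck \emph{long} if $\ell:=\log(S_I/s_I)\ge\ell_0$. The long necks cut the forks into \emph{blocks}, which form a tree. Each block is connected by steps of absolutely bounded length. For if a fork has no larger fork at bounded distance above it, it lies at the top of an isolated cluster, and so at the top of its block. By Lemma \ref{depth}, each block has a marker of weight $1$ within distance $R_1$.

A \emph{chart} for a block consists of such a marker $a$ and a frame $g_ao$, where the \emph{offset} $o$ lies in the unit ball of $G$. If the block is symmetric about $\R$ on a disc component, we replace $g_a$ by $z\mapsto\operatorname{Re}z_a+r_az$ and take $o\in G_\R$. Conjugate blocks get conjugate charts. A \emph{charted solution} has a chart for every block. We use the outermost chart as the coordinate on its domain.

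Let $u_0$ be a charted solution. For each long neck and each neck around a special point, with centre $c$ and outer radius $S$, define
\[\psi(z):=c+S\varphi_1(z)\,b+e^{\varphi_2(z)t}(z-c).\]
The cutoffs $\varphi_1,\varphi_2$ equal $1$ inside the neck and $0$ outside. They change over regions of bounded modulus, at the outer end for $\varphi_1$ and at the middle for $\varphi_2$. The parameters $b,t$ are small complex numbers, real for a neck centred on $\R$, and $t=0$ at a special point. Conjugate necks get conjugate parameters. Let $\lambda$ be the list of parameters, and let $\Psi_\lambda$ be the composition of the maps $\psi$, innermost first. It is affine in the region of each block. Use the norm
\[|\lambda|:=\max\big\{|b|,\ e^{-\delta\ell/2}|t|\big\}.\]
Fix an exponential map on $X$ for which the sheets of $L$ are totally geodesic.

\begin{prop}\label{boxes}
Given $\eta>0$, the charted solutions with $1+m_u(\C)\le N$ can be divided into sets, called boxes, with the following properties.
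\begin{enumerate}
\item A box contains a reference solution $u_0$. Each member has the form $\exp_{u_0}(v)\circ\Psi_\lambda^{-1}$, where $\|v\|\le\eta$ and all $|b|,|t|\le\eta$. The map $\Psi_\lambda$ matches charts and special points, and $(\lambda,v)$ determines the member.
\item $\displaystyle\sum_{\text{boxes}}\ \prod_{\text{long necks of }u_0}e^{-\delta\ell/2}\le C^N$.
\end{enumerate}
\end{prop}

\pf Fix a $1$-net $\Gamma\subset\mathcal D$, and regard its points as frames without rotation. Record the following data about a charted solution.
\begin{enumerate}
\item For each block, the points of $\Gamma$ within distance $1$ of the block, as seen in its chart.
\item For each long neck, recorded points $h$ and $h'$ near its inner and outer ends, and the affine map $z\mapsto b+e^{-t}z$ between the corresponding frames. Here $|b|\le C_0$ and $\operatorname{Re}t=\ell+O(1)$. We record $b$ and $t$ to a precision $c\eta$, and use the real parts of the centres if the neck is centred on $\R$.
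\item For each special point, a recorded point near the outer end of its neck, and its position in that frame to precision $c\eta$.
\end{enumerate}
A block with $n$ recorded points gives a subset of $\Gamma$ connected by bounded steps, within distance $C_0n$ of the origin. There are at most $C^n$ of these, as $\Gamma$ has bounded geometry, and the numbers $n$ add to at most $CN$. There are at most $C^N$ ways to arrange the blocks in a tree and to choose the points at which necks attach. Finally, the sum of $e^{-\delta\ell/2}$ over the possible records of one neck is finite. So the weighted number of records is at most $C^N$.

Two charted solutions with the same record are related by a unique $\Psi_\lambda$ matching charts and special points, and its parameters are $O(c\eta)$. Their blocks agree up to a bounded distance, so $\Psi_\lambda$ preserves Whitney scales and $\tau$ up to bounded factors. By Proposition \ref{gradient}, the maps $u\circ\Psi_\lambda$ all satisfy $r|du|+r^2|\nabla du|\le C\tau^{2\delta}$ in one fixed geometry.

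Our norm uses the smaller exponent $\delta$. So two such maps are $\eta$-close once their $1$-jets and boundary lifts nearly agree on a fine net in the region $\{\tau\ge\eta'\}$, where $\eta'$ depends only on $\eta$. This net has $O(N)$ points, which splits each record into at most $C^N$ classes. Lastly, record which marker of the reference solution is used in each chart. This costs at most $Cn$ choices for a block with $n$ points. That markers can be compared within a class is shown in the next proof. \stop

\begin{prop}\label{graph}
Suppose $\eta$ and then $\epsilon$ are small. In a box, every marker of positive weight is the continuation of a marker of $u_0$. Assign parameters to the markers of $u_0$, fix the $\xi_{a,j}$ with $(a,j)\notin\mathcal I$, and use $\zeta_{a,j}:=\epsilon2^{-10j}\xi_{a,j}$ as coordinates for the rest. Put $\Pi:=1-Q\mathcal L$, a projection onto $\ker\mathcal L$.

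On the set of solutions in the box, $v$, $\zeta$ and the offsets are $C$-Lipschitz functions of
\[\big(\Pi(v,\zeta),\ \lambda,\ \ev(v)\big).\]
The linearization of (\ref{equation}) in $(v,\zeta)$, together with $\ev$, is surjective. This remains true if the frames and weights of the markers are held fixed.
\end{prop}

\pf We first estimate the distortion caused by $\Psi_\lambda$. Let $g$ be a frame at bounded distance from a block, and let $A$ be the affine map given by $\Psi_\lambda$ on that block. Put $\Psi:=g^{-1}A^{-1}\Psi_\lambda g$, and use a dot for derivatives in the direction $\dot\lambda$.

A neck of outer radius $S$ moves points by at most $CS|\dot\lambda|$, and contributes at most $CS^2|\dot\lambda|$ to $\int|\nabla\dot\Psi|$. This is because its middle has radius $e^{-\ell/2}S$. Necks at the same level of nesting bound disjoint discs, and the radii and total areas decrease geometrically with the level. So on any fixed disc,
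\begin{equation}\label{near}
\sup|\dot\Psi|+\int|\nabla\dot\Psi|\le C|\dot\lambda|.
\end{equation}

Now consider a Whitney disc at distance $d$ from $g$, with centre $z$ in the coordinate of $g$. It is separated from $g$ by at most $C(1+d)$ necks. The parameter $t$ of a neck matters only if the middle of that neck is crossed, and then $\ell\le2d+C$. Each neck distorts lengths by a factor $1+O(\eta)$. So on this Whitney disc, $\Psi$ distorts lengths and $1+|z|$ by at most $Ce^{C\eta d}$, and
\begin{equation}\label{far}
(1+|z|)^{-1}|\dot\Psi|+|\nabla\dot\Psi|\le Ce^{d/20}|\dot\lambda|.
\end{equation}

Next we show that test integrals in the frame $Ag$ are $C$-Lipschitz functions of $(\lambda,v)$. For $u$, this follows from (\ref{near}) by changing variables.

For $\theta_u$, let $\Delta$ be the size of the change in $(\lambda,v)$, and work in the frame $g$. There are two effects. The first is that discs are moved by at most $C\Delta$. Since $\theta_u$ increases with the radius, this changes $\theta_u$ by at most $C\Delta$ in $L^1_{loc}$.

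The second effect is the change in the energy density. The Beltrami coefficient of $\Psi_\lambda$ changes by at most $C\Delta\tau^{-\delta}$, because $\tau\approx e^{-\ell/2}$ at the middle of a neck. For a solution, $r|du|\le C\tau^{2\delta}$ compensates for this. So the square root of the mass of a disc $B$ containing no special point changes by at most
\[C\Delta\Big(\int_Br^{-2}\Big)^{1/2}.\]
Fix the centre of $B$, and let $\rho_*$ be the radius at which it first contains a seed of $u_0$. Beyond that radius $\theta_u=1$ throughout the box, as seeds of the first kind have mass to spare. Inside it, $r$ is at least a constant times the distance to the circle of radius $\rho_*$. So for radius $\rho<\rho_*$, the integral is at most $C\rho_*/(\rho_*-\rho)$. The square root of this is locally integrable in $\rho$, with a uniform bound. Hence this effect is also at most $C\Delta$ in $L^1_{loc}$.

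Markers of solutions lie near blocks, so Lemma \ref{markers} now applies. They continue to markers of $u_0$, and their frames and weights are $C$-Lipschitz in $(\lambda,v)$. In particular the offsets are $C$-Lipschitz.

Pull (\ref{equation}) back by $\Psi_\lambda$, and write it as $\mathcal F(\lambda,v,\zeta)=0$, using parallel transport to $u_0^*TX$. We claim that for two solutions $(\lambda,x)$ and $(\lambda',x')$, where $x=(v,\zeta)$,
\begin{equation}\label{difference}
\|\mathcal L(x-x')\|\le C(\eta+\epsilon)\|x-x'\|+C|\lambda-\lambda'|+|\ev(v)-\ev(v')|.
\end{equation}
There are three contributions to $\mathcal F(\lambda,x)-\mathcal F(\lambda',x')$.
\begin{enumerate}
\item The derivative in $v$ of the Cauchy--Riemann term is $D+O(\eta)$. Its change with $\lambda$ is $du$ times the change in the Beltrami coefficient, which has norm at most $C|\lambda-\lambda'|$.
\item With $\xi$ fixed, the marker $a$ changes $r\Psi_\lambda^*\Xi$ by at most $C\epsilon\Delta\,e^{-0.9d_a}D_a^{-9}$. This follows from (\ref{far}), Lemma \ref{sum}, and the Lipschitz bound on its frame and weight. Since $e^{-d_a}\le C\tau$, these terms add to at most $C\epsilon\Delta\tau^{1/2}$.
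\item The dependence on $\zeta$ is linear. For $(a,j)\in\mathcal I$ the weight is $1+O(\eta)$. The marker $a(p)$ belongs to the block of $p$, and conjugating by $2^{-j}$ does not increase distances from the identity in $G$. So $g_a2^j$ is within $O(\eta)$ of its reference position in the chart of that block. By (\ref{far}), this term differs from the corresponding term of $\mathcal L$ by an operator of norm $O(\eta)$.
\end{enumerate}
This proves (\ref{difference}). Since $x-x'=\Pi(x-x')+Q\mathcal L(x-x')$, the first term on its right side can be absorbed. This gives the Lipschitz bound.

The same estimates show that each linearization in the statement is within $C(\eta+\epsilon)$ of $\mathcal L$, so it is surjective. \stop

\section{Convergence}

Define the \emph{weight} of a pair $(k,\beta)$ to be
\[w(k,\beta):=\omega(\beta)+\epsilon(k-1).\]
This is additive when polygons are glued. Measure forms on $\cR^{k+1}$ by their coefficients in products of fixed coordinate charts. Write $K\circ_iK'$ for the form obtained by identifying the $i$th input of $K$ with the output of $K'$ and integrating over that copy of $\cR$.

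\begin{thm}\label{main}
Let $(X,\omega)$ be a closed symplectic manifold, and let $L\to X$ be a closed, oriented, spin Lagrangian with transverse double points. For every small $\epsilon>0$, the currents $K_{k,\beta}$ of Definition \ref{kernel} have the following properties.
\begin{enumerate}
\item $K_{k,\beta}=0$ unless $w(k,\beta)\ge\epsilon(k+1)/4$.
\item $K_{k,\beta}$ is a bounded measurable form, and there is a constant $C$ so that for all $E\ge0$,
\[\sum_{w(k,\beta)\le E}\|K_{k,\beta}\|_\infty\le C^{E+1}.\]
\item With the signs of the $A_\infty$ relations,
\[dK_{k,\beta}=\sum_{k'+k''=k+1}\ \sum_{\beta'+\beta''=\beta}\ \sum_i\pm K_{k',\beta'}\circ_iK_{k'',\beta''}.\]
\item For small $\epsilon$, any two choices of $J$ and the auxiliary data are joined by a chain of families of forms on $[0,1]\times\cR^{k+1}$. Each family is constant near the ends, and satisfies items 1--3 with $\circ_i$ taken fibrewise over $[0,1]$. The same is true for two small values of $\epsilon$, using the larger to define $w$.
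\item Let $\sigma$ be a smooth simplex in $\cR^{k+1}$. Suppose the stable $J$-holomorphic polygons of class $\beta$ with $\ev\in\sigma$ are isolated, have smooth domains, avoid $\partial\sigma$, and are cut out transversely. Then for small enough $\epsilon$, the integral of $K_{k,\beta}$ over almost every small translate of $\sigma$ is their signed count.
\end{enumerate}
\end{thm}

In more familiar terms, let $\mathcal A$ be the complex of bounded forms on $\cR$ with bounded exterior derivative. Integration against $K_{k,\beta}$ defines $m_{k,\beta}:\mathcal A^{\otimes k}\to\mathcal A$. By item 3, the operations $m_k:=\sum_\beta T^{\omega(\beta)}m_{k,\beta}$, with $d$ added to $m_1$, form a curved $A_\infty$ algebra. If $L$ is a union of embedded Lagrangians, this algebra is the Fukaya category with those objects. Item 4 provides an algebra of forms on $[0,1]\times\cR$ with the same bounds. Restriction to either end is a strict $A_\infty$ morphism and a quasi-isomorphism for $d$. This is what we mean by convergent homotopy equivalence.

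\begin{cor}\label{minimal}
The transferred $A_\infty$ structure on the finite dimensional space $H^*(\cR;\C)$ satisfies
\[\sum_{k,\beta}\|m_{k,\beta}\|\,T^{w(k,\beta)}<\infty\]
for all small real $T>0$. For each such $T$ it is a curved $A_\infty$ algebra over $\C$, and the Maurer--Cartan map $b\mapsto\sum_km_k(b,\dots,b)$ is holomorphic on the ball $\|b\|<T^\epsilon$.
\end{cor}

\pf The transferred operations are sums over planar trees, with an operation $m_{k,\beta}$ at each vertex and the Hodge homotopy $d^*\Delta^{-1}$ on each internal edge \cite{FOOO}. This homotopy and the harmonic projection are bounded on $L^\infty$, say by $C_1$. By items 1 and 2, the series
\[F(T,y):=\sum\|m_{k,\beta}\|T^{w(k,\beta)}y^k\]
for the operations on $\mathcal A$ converges at $y=2$ for small $T$, and $F(T,2)\to0$ as $T\to0$. Since $w$ is additive, the sum over trees is dominated by the iterates of $y\mapsto1+C_1F(T,y)$. These stay below $2$ once $C_1F(T,2)\le1$. \stop

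\medskip
We now prove Theorem \ref{main}. Item 1 is Corollary \ref{energy}. That corollary also shows that when $w(k,\beta)\le E$, we may take $N$ to be a constant multiple of $E+1$.

\begin{lemma}\label{bound}
The currents $K_{k,\beta}$ are well defined and satisfy item 2.
\end{lemma}

\pf Near any polygon, Proposition \ref{graph} shows that the solutions of a branch, with $\zeta$ free, form a smooth manifold on which $\ev$ is a submersion. To see smoothness, first regard the frames and weights of the markers as free parameters. This gives a regular family of ordinary inhomogeneous equations. The conditions which determine the frames and weights are smooth on this family, and are transverse. By Sard's and Fubini's theorems, $\mathcal M_\xi$ is locally a weighted union of oriented manifolds of the expected dimension, for almost all $\xi$.

Let $\alpha=f\,dp_J$ be a monomial in coordinates $p$ on $\cR^{k+1}$, whose degree is the expected dimension. We shall bound $\mathbb E\int|\ev^*\alpha|$. Each solution has charts whose offsets $o$ fill a product of unit balls, of volume at least $C^{-N}$. At the cost of a factor $C^N$, we may therefore count charted solutions and integrate over $o$ as well.

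Fix a box, a branch, and the parameters outside $\mathcal I$. Write $y:=(\Pi(v,\zeta),\lambda)$. By Proposition \ref{graph}, the solutions form a Lipschitz graph over a set of points $(y,p)$. Let $g$ be the sum of the dimensions of the offsets. The outermost block contributes $2$ to $g$, the other blocks contribute the parameters of the long necks, and the inputs contribute $k$ further parameters to $\lambda$. So the space of $(y,p)$ has dimension
\[\ind D+|\mathcal I|\dim W+k+g-2.\]
This is the dimension of the space of $(\zeta,o,p_J)$, and it is at most $CN$.

Normalize Lebesgue measure on the spaces of $y$, $\zeta$ and $o$ so that their unit balls have volume $1$. By Lemma \ref{depth}, the probability density of $\zeta$ is at most
\[\prod_{(a,j)\in\mathcal I}\big(C\epsilon^{-1}2^{10j}\big)^{\dim W}\le C^N.\]
So by the coarea formula, the contribution of this box is at most
\[C^N\int|f(p)|\,\Big|\det\frac{\partial(\zeta,o,p_J)}{\partial(y,p)}\Big|\,dy\,dp.\]
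A linear map of norm at most $C$ sends the unit ball into the ball of radius $C$. The determinant is therefore at most $C^N$. The parameter $t$ of a long neck ranges over a ball of radius $\eta e^{-\delta\ell/2}$ in our norm, and the other components of $y$ are bounded. So $y$ ranges over a set of volume at most $C^N\prod e^{-\delta\ell/2}$, and the contribution is at most
\[C^N\|f\|_{L^1}\prod e^{-\delta\ell/2}.\]

Average over the branches and the remaining parameters, and sum over the boxes using Proposition \ref{boxes}. Each box lies in a single class $\beta$, and there are at most $C^k$ monomials. By the duality of $L^1$ and $L^\infty$, item 2 follows. \stop

\begin{lemma}\label{relation}
The forms $K_{k,\beta}$ satisfy item 3.
\end{lemma}

\pf It suffices to verify the identity after integrating over almost every small coordinate cube $\sigma\subset\cR^{k+1}$ of the appropriate dimension. For this dimension, $\mathcal M_\xi\cap\ev^{-1}(\sigma)$ is one dimensional for almost all $\xi$. We use Lemma \ref{compact} to describe its ends.

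Consider stable solutions of a given combinatorial type. Apply Proposition \ref{graph} to each component. Different components use different parameters $\xi^i$, and the values at all special points and at $\infty$ are among the free coordinates of the graphs. Imposing the matching conditions and $\ev\in\sigma$ therefore leaves a Lipschitz graph of the expected dimension.

Suppose there is an interior node, or two boundary nodes, or one node together with the condition $\ev\in\partial\sigma$. Then this graph has smaller dimension than the space of $(\zeta,o)$, so its image there has measure zero. Since every solution gives an open set of offsets, for almost all $\xi$ no such solutions exist.

The remaining ends lie over $\partial\sigma$, or converge to a pair of solutions joined at one boundary node. For almost all $\xi$ these are transverse, and by compactness there are finitely many of them.

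Fix such a pair and a branch near it. As before, regard the frames and weights of the markers, and $\zeta$, as free parameters. The equation becomes an ordinary inhomogeneous equation, which is regular by Proposition \ref{graph}. Gluing identifies its nearby solutions with $\mathcal V\times(\ell_0,\infty]$.

Now require that the frames and weights are those given by our rules, that $\zeta$ takes its given value, and that $\ev\in\sigma$. These conditions are the vanishing of a map from $\mathcal V\times(\ell_0,\infty]$ to a vector space of dimension $\dim\mathcal V$. By the proof of Lemma \ref{compact}, this map is continuous up to $\ell=\infty$, where it has a nondegenerate zero. Its degree on $\mathcal V\times\{\ell\}$ is therefore the sign of the pair, for all large $\ell$. So if we truncate the one dimensional space at a large regular value of $\ell$, the signed number of ends near this pair is the boundary sign of the pair.

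The truncated space is compact and is locally a weighted union of oriented one-manifolds. Its weighted boundary therefore has total sign $0$. Take expected values. By the coarea formula, the ends over $\partial\sigma$ contribute $\int_{\partial\sigma}K_{k,\beta}$.

For a broken pair, the equation on each polygon involves only its own markers, and the two sets of markers have independent parameters. Since $\ev$ is a submersion on both families, Fubini's theorem shows that these ends contribute
\[\sum\pm\int_\sigma K_{k',\beta'}\circ_iK_{k'',\beta''}.\]
The expected values are finite for almost every $\sigma$ by Lemma \ref{bound}. This proves the identity. \stop

\begin{lemma}
Items 4 and 5 hold.
\end{lemma}

\pf All our estimates hold uniformly for a smooth family of data over $[0,1]$. The parameter enters Proposition \ref{graph} as one more free coordinate, and is treated like a coordinate of $\ev$ in Lemmas \ref{bound} and \ref{relation}. This allows us to vary $J$, and to vary $\epsilon$ within a compact range of small positive values.

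Now take two choices of the auxiliary data, with perturbations $\Xi$ and $\Xi'$. Consider the equations given by $\Xi+s\Xi'$ and by $s\Xi+\Xi'$, for $0\le s\le1$. Apart from the existence of seeds, the proof of Proposition \ref{gradient} used only the bounded density of markers and the energy bound (\ref{mass}). For small $\epsilon$ it therefore applies using the seeds of either choice. In particular, the markers of each choice lie near the forks of the other. The two sets of forks are then within bounded distance of each other, and the resulting norms are equivalent.

The Lipschitz estimates for each perturbation now hold as before. For Lemma \ref{inverse}, use the perturbation whose coefficient is $1$. The rest of the argument is unchanged, and the two families join $\Xi$ to $\Xi'$. Reparametrizing them to be constant near the ends proves item 4.

For item 5, Lemma \ref{compact} shows that for small $\epsilon$, every perturbed solution over a small translate of $\sigma$ is near one of the given polygons. The argument applies uniformly in $\xi$, since the estimates do. Near such a polygon, each branch is a perturbation of $\dbar_J$ whose size and Lipschitz constant are $O(\epsilon)$. So it has exactly one solution there, with the same sign. The weights of the branches add to $1$. \stop

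\medskip
Theorem \ref{main} is now proved.

\end{document}
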